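\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vp}{\varphi}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Zb}{\overline{\mathbf Z}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\sK}{{\mathscr K}}
\newcommand{\sN}{{\mathscr N}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\sV}{{\mathscr V}}
\newcommand{\sX}{{\mathscr X}}
\newcommand{\sY}{{\mathscr Y}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fg}{{\mathfrak g}}
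\newcommand{\fz}{{\mathfrak z}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\uHom}{\underline{\Hom}}

\title{Integral representations of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a Chevalley group and let $Y$ be a smooth complex variety. Coccia and Litt have conjectured that integral points are potentially dense in the relative $G$-character varieties of $Y$. For curves, this was known for $\SL_2$ and $\PGL_2$, and for $\SL_r$ with quasi-unipotent boundary monodromy. We prove the conjecture for all curves, all $G$, and all integral boundary data, already at the level of representation varieties. In genus at least two, the conjugacy classes at the punctures may be prescribed exactly. For punctured curves, $G$ may be disconnected.
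\end{abstract}

\section{Introduction}

Let $K \subset \Qb$ be a number field, and let $G$ be a smooth affine $\sO_K$-group scheme such that $G^0$ is split reductive and $G/G^0$ is finite \'etale. Let $\chi: G \to G/\!/G$ be the adjoint quotient, and let
\[
\Pi = \langle a_1, b_1, \dots, a_g, b_g, c_1, \dots, c_n \mid [a_1, b_1] \cdots [a_g, b_g]\, c_1 \cdots c_n = 1 \rangle
\]
be the fundamental group of a smooth complex curve of genus $g$ with $n$ punctures. Given $C = (C_j) \in (G/\!/G)(\Zb)^n$, let $R_C \subset \uHom(\Pi, G)_{\Qb}$ be the (possibly reducible) variety of those $\rho$ with $\chi(\rho(c_j)) = C_j$ for all $j$. The \textit{relative character variety} $X_C$ is the fiber over $C$ of
\[
\uHom(\Pi, G)/\!/G \to (G/\!/G)^n.
\]
If $\sX$ is an affine $\sO_K$-scheme of finite type and $V \subset \sX_{\Qb}$ is a subvariety, then integral points are \textit{potentially dense} in $V$ if there is a single number field $L$ for which $V \cap \sX(\sO_L)$ is Zariski dense in $V$. Coccia and Litt \cite{CL} conjectured that, for a Chevalley group $G$, this holds for the relative character varieties of every smooth quasi-projective complex variety. Our main result settles their conjecture for curves.

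\begin{theorem}\label{theorem:main}
Suppose that $G = G^0$, or $n \geq 1$, or $g \leq 1$. Then integral points are potentially dense in $R_C$ and in $X_C$.
\end{theorem}

In higher genus we can replace the fibers of $\chi$ by arbitrary conjugacy classes.

\begin{theorem}\label{theorem:exact}
Suppose that $G = G^0$ and $g \geq 2$. Let $\sC_1, \dots, \sC_n$ be conjugacy classes in $G_{\Qb}$ with $\chi(\sC_j) \in (G/\!/G)(\Zb)$. Then integral points are potentially dense in
\[
R_{\sC} = \{\rho \in \uHom(\Pi, G)_{\Qb} : \rho(c_j) \in \sC_j \text{ for all } j\}.
\]
\end{theorem}

The closest earlier results are as follows.
\begin{enumerate}
    \item For $G = \SL_2$ and $G = \PGL_2$, the conjecture is proved in \cite{CL} for varieties of any dimension. The proof reduces to curves, and then finds an integral point with Zariski dense orbit under the mapping class group.
    \item For $G = \SL_r$ and quasi-unipotent boundary monodromy, potential density in the character varieties of curves is proved in \cite{OpenAI}. There the conjugacy classes may be prescribed exactly in every genus, and integrality is measured in the ambient character variety.
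    \item For $\SL_2$, Whang \cite{Whang} describes the structure of the set of integral points under the mapping class group. In any rank and dimension, de Jong and Esnault \cite{dJE} use the Langlands correspondence to produce irreducible $\Zb_\ell$-local systems for every $\ell$, given one irreducible complex local system with torsion determinant and quasi-unipotent boundary monodromy.
\end{enumerate}

\begin{remark}
In comparison with (2), our theorems place no restriction on the type of $G$, they allow boundary eigenvalues which are arbitrary algebraic units, and they produce homomorphisms $\Pi \to G(\sO_L)$ rather than only integral characters. They do not recover (2) for non-regular classes in genus $0$ or $1$. Enlarging the number field cannot be avoided, as one sees already for $G = \bG_m$.
\end{remark}

One ingredient is a lemma of Cotner \cite{Cotner}, who proves finiteness of morphisms of character varieties by converting integrality into boundedness: a bounded subgroup fixes a point of the Bruhat--Tits building, and after a ramified extension it can be conjugated into the integral points of the given model. Combined with Rumely's local-global principle, this produces many $\Zb$-points, but with no control on their fields of definition. Such control comes from tori. Call a scheme of the form $\bG_m^a \times \bA^b$ a \textit{cell}.

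\begin{theorem}\label{theorem:criterion}
Let $\Gamma$ be a finitely generated group, and let $V \subset \uHom(\Gamma, G)_{\Qb}$ be an irreducible closed subvariety which is stable under $G^0$-conjugation. Suppose that
\begin{enumerate}
    \item some $\rho \in V(\Qb)$ has bounded image under every embedding $\Qb \to \Qb_p$, for every $p$, and
    \item there is a dominant $\Qb$-morphism from a cell to $V$.
\end{enumerate}
Then integral points are potentially dense in $V$.
\end{theorem}

For $n \geq 1$, we show in Section~\ref{section:cells} that $R_C$ is a finite union of such subvarieties. The tool is Deodhar's decomposition \cite{Deodhar}, which was applied to $\mathrm{GL}_r$-character varieties by Mellit \cite{Mellit}; the open cells are akin to the charts of Fock and Goncharov \cite{FG}. Because we cover \textit{every} point of $R_C$, we need no information about its irreducible components. Theorem~\ref{theorem:criterion} also handles the closed surface of genus one.

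For Theorem~\ref{theorem:exact}, which includes the closed surfaces of higher genus, we have no dominant cell. Instead we fix the conjugacy classes of the $\rho(a_i)$. Each eigenflag of the $\rho(a_i)$ then behaves like an additional puncture, and in Section~\ref{section:fibers} we use these flags to find enough split tori through a general point to span the tangent space of a fiber of the commutator map. Dehn twists account for the remaining directions, in the spirit of \cite{Goldman} and \cite{CL}.

\section{Preliminaries}\label{section:prelim}

Varieties are over $\Qb$ unless we say otherwise, and $[a, b] = aba^{-1}b^{-1}$. A subset of $G(\Qb_p)$ is \textit{bounded} if every regular function is bounded on it. We rely on the following two results.
\begin{enumerate}
    \item \cite[Lemma 4.3]{Cotner} Let $E$ be a $p$-adic field containing $K$ and let $\Delta \subset G(E)$ be a bounded subgroup. There exist a finite extension $E'/E$ and $\gamma \in G^0(E')$ with $\gamma \Delta \gamma^{-1} \subset G(\sO_{E'})$. (For connected groups this goes back to Larsen \cite{Larsen} and Serre \cite{Serre}.)
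    \item \cite{Rumely}, \cite{MB} Let $L$ be a number field and let $\sV \to \Spec \sO_L$ be separated, surjective, and of finite type, with $\sV$ irreducible and $\sV_L$ geometrically irreducible. Then $\sV(\Zb) \neq \emptyset$.
\end{enumerate}

\begin{lemma}\label{lemma:rumely}
Let $\sX$ be an affine $\sO_K$-scheme of finite type and let $V \subset \sX_{\Qb}$ be an irreducible closed subvariety. If $V$ has a point in $\sX(\Zb_p)$ for every $p$ and every embedding $\Qb \to \Qb_p$, then $V \cap \sX(\Zb)$ is dense in $V$.
\end{lemma}

\begin{proof}
Let $W \subsetneq V$ be closed, let $L$ be a field of definition for $V$ and $W$, and let $\sV$ be the closure of $V$ in $\sX_{\sO_L}$. By hypothesis all fibers of $\sV$ are nonempty, so by flatness they have dimension $\dim V$. The fibers of the closure $\overline{W}$ have smaller dimension. Thus fact (2) applies to $\sV \smallsetminus \overline{W}$.
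\end{proof}

\begin{lemma}\label{lemma:torus}
Let $L$ be a number field with $\sO_L^\times$ infinite, let $\sX$ be an affine $\sO_L$-scheme of finite type, and let $\theta: S \to \sX_L$ be an $L$-morphism from a cell. The set of $Q \in S(L)$ with $\theta(Q) \in \sX(\sO_L)$ is either empty or dense in $S$.
\end{lemma}

\begin{proof}
Suppose the set is nonempty. After translating, we may assume that it contains $(1, 0) \in \bG_m^a \times \bA^b$. Embed $\sX$ in an affine space. The coordinates of $\theta$ are Laurent polynomials with coefficients in $M^{-1}\sO_L$ for some integer $M \geq 1$. If $\epsilon \in (\sO_L^\times)^a$ is congruent to $1$ modulo $M$ and $\xi \in (M\sO_L)^b$, then $\theta(\epsilon, \xi) - \theta(1, 0)$ has integral coordinates. Such points $(\epsilon, \xi)$ are dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:criterion}]
Since $\Gamma$ is finitely generated and $V$ is $G^0$-stable, fact (1) shows that $V$ has a $\Zb_p$-point for every embedding $\Qb \to \Qb_p$. By Lemma~\ref{lemma:rumely}, the $\Zb$-points of $V$ are dense. If $\theta: S \to V$ is a dominant morphism from a cell, then its image contains a dense open set, so $\theta(Q)$ is integral for some $Q \in S(\Qb)$. Now apply Lemma~\ref{lemma:torus} to a number field with infinitely many units over which $\theta$ and $Q$ are defined.
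\end{proof}

\section{Covering representation varieties by cells}\label{section:cells}

In this section we prove Theorem~\ref{theorem:main} for $n \geq 1$. Fix a pinning of $G^0$, with Borel subgroup $B = TU$ and root homomorphisms $x_\alpha$. The stabilizer of the pinning meets every component of $G_{\Qb}$, so by \cite[Lemme 5.11]{BS} it contains a finite subgroup $F$ with the same property. The group $F$ acts on $G^0$ by automorphisms defined over $\bZ$, so we may form the groups
\[
\sK = G^0(\Zb)F, \qquad \sN = N_{G^0}(T)(\Zb)F.
\]
We do not claim that $\sK \subset G(\Zb)$, but $\sK$ is bounded under every embedding $\Qb \to \Qb_p$, and this is all that Theorem~\ref{theorem:criterion} requires. Note that $\sK \cap T(\Qb) = T(\Zb)$, since $F \cap G^0$ is finite and central in $G^0$. By the Bruhat decomposition, each element of $G(\Qb)$ lies in $U \nu U$ for a unique $\nu \in N_G(T)(\Qb) = \sN \cdot T(\Qb)$.

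\begin{lemma}\label{lemma:boundary}
Let $C \in (G/\!/G)(\Zb)$. There is a finite set $\Sigma_C \subset F \cdot T(\Zb)$ such that $\chi^{-1}(C)$ is the union of the $G^0$-conjugates of the sets $sU$, for $s \in \Sigma_C$.
\end{lemma}

\begin{proof}
By \cite[Theorem 7.2]{Steinberg}, every $x \in G(\Qb)$ normalizes a Borel subgroup of $G^0$. Hence $x$ is $G^0$-conjugate into $ftU$ for some $f \in F$ and $t \in T(\Qb)$. The torus $T$ is the product of $(T^f)^0$ and the image of $\tau \mapsto f^{-1}\tau f \tau^{-1}$, so after conjugating by $T$ we may assume $t \in (T^f)^0$. The sum of the positive coroots commutes with $ft$ and contracts $U$, so $\chi$ is constant on $ftU$.

It remains to see that the $t \in (T^f)^0$ with $\chi(ft) = C$ are integral and finite in number. Choose a faithful self-dual representation of $G_K$. It has a $G$-stable lattice, so the coefficients of its characteristic polynomial lie in $\sO_K[G]^G$. Thus the eigenvalues of $ft$ are determined by $C$, and they are algebraic units. Those of $t$ differ from them by $|F|$th roots of unity. Since the weights of the representation generate $X^*(T)$, we are done.
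\end{proof}

Let $\bT$ be a split torus. We say that a morphism $\bT \times \bA^b \to G_{\Qb}$ is \textit{in normal form} if it is a product $y \cdot \nu\vp \cdot y'$, where $\nu \in \sN$ is constant, $\vp: \bT \to T$ is a homomorphism, and $y, y': \bT \times \bA^b \to U$ are defined over $\Zb$. The next lemma is a form of the decomposition in \cite{Deodhar} which keeps track of the torus part.

\begin{lemma}\label{lemma:deodhar}
Let $\nu_1, \dots, \nu_k \in \sN$, let $\vp_1, \dots, \vp_k: \bT \to T$ be homomorphisms, and define $P: \bT \times U^k \to G_{\Qb}$ by
\[
P(\tau, v) = v_1 \nu_1 \vp_1(\tau) \cdots v_k \nu_k \vp_k(\tau).
\]
There are finitely many $\Zb$-morphisms $\theta: (\bT \times \bG_m^a) \times \bA^b \to \bT \times U^k$ over $\bT$, jointly surjective on $\Qb$-points, such that each $P \circ \theta$ is in normal form.
\end{lemma}

\begin{proof}
We induct on $k$, the case $k = 0$ being trivial. For a simple root $\alpha$, let $\sigma_\alpha$ be the image of $\left(\begin{smallmatrix} 0 & -1 \\ 1 & 0 \end{smallmatrix}\right)$ under the corresponding map $\SL_2 \to G^0$. Using a reduced word, write $\nu_k = \sigma_{\alpha_1} \cdots \sigma_{\alpha_\ell} \nu_0$, where $\nu_0 \in \sN$ normalizes $U$. The equation
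\[
v_k \nu_k = x_{\alpha_1}(z_1)\sigma_{\alpha_1} \cdots x_{\alpha_\ell}(z_\ell)\sigma_{\alpha_\ell} \cdot \nu_0 \cdot u
\]
defines an isomorphism of $\Zb$-schemes $U \cong \bA^\ell \times (U \cap \nu_k^{-1} U \nu_k)$, $v_k \mapsto (z, u)$, whose last factor is an affine space. Right multiplication by $\nu_0$, by $u$, or by $\vp_k(\tau)$ preserves normal form. It therefore suffices to treat the product of a normal form $y \cdot \nu\vp \cdot y'$ on a cell $S$ with $x_\alpha(z)\sigma_\alpha$, where $z$ is a new coordinate.

The kernel of the projection $U \to U_\alpha$ is normalized by $\sigma_\alpha$. So if $x_\alpha(e)$ is the projection of $y'$ and $z' = z + e$, then the product equals
\[
y \cdot \nu\vp \cdot x_\alpha(z')\sigma_\alpha \cdot y''
\]
for some $\Zb$-morphism $y'': S \times \bA^1 \to U$. We use $z'$ in place of $z$ as a coordinate. If $\nu(\alpha) > 0$, then moving $x_\alpha(z')$ to the left of $\nu\vp$ gives a normal form. If $\nu(\alpha) < 0$, we split $S \times \bA^1$ into two cells. Where $z' = 0$, the product is already in normal form. Where $z' \neq 0$, we have
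\[
x_\alpha(z')\sigma_\alpha = x_{-\alpha}(1/z') \, \alpha^\vee(z') \, x_\alpha(-1/z').
\]
Moving $x_{-\alpha}(1/z')$ to the left gives a normal form with the same $\nu$, and with $\vp$ replaced by $\vp \cdot \alpha^\vee(z')$.
\end{proof}

\begin{lemma}\label{lemma:punctured}
If $n \geq 1$, then integral points are potentially dense in $R_C$.
\end{lemma}

\begin{proof}
Let $\rho \in R_C$, and write $a_i, b_i, c_j$ for the images of the generators. By Lemma~\ref{lemma:boundary}, after conjugating by $G^0$ we have $c_n \in s_n U$ with $s_n \in \Sigma_{C_n}$. By the same lemma and the Bruhat decomposition, each $c_j$ with $j < n$ has the form
\[
c_j = u_1 \cdot \lambda s_j \cdot u_2 \cdot \lambda^{-1} \cdot u_1^{-1}, \qquad s_j \in \Sigma_{C_j}, \quad \lambda \in N_{G^0}(T), \quad u_1, u_2 \in U.
\]
Similarly, for each $i$ we may write $a_i = u_1 \lambda u_2$ and $b_i = u_3 \lambda' u_4$ with $\lambda, \lambda' \in N_G(T)$, so that
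\[
[a_i, b_i] = u_1 \cdot \lambda \cdot (u_2u_3) \cdot \lambda' \cdot (u_4u_2^{-1}) \cdot \lambda^{-1} \cdot (u_1^{-1}u_4^{-1}) \cdot \lambda'^{-1} \cdot u_3^{-1}.
\]
Write each $\lambda$ and $\lambda'$ as the product of an element of $T$ with one of finitely many fixed coset representatives in $\sN$. Fix these representatives and the $s_j$; there are finitely many choices. The remaining parameters range over $\bT \times U^k$, where $\bT = T^{2g + n - 1}$ and $k = 4g + 2(n - 1)$. A parameter gives a point of $R_C$ with $c_n \in s_nU$ exactly when
\begin{equation}\label{equation:relation}
[a_1, b_1] \cdots [a_g, b_g]\, c_1 \cdots c_{n-1} \in U s_n^{-1}.
\end{equation}

In each of the two displayed expressions, the unipotent factors other than the last form a system of coordinates on the relevant power of $U$. The last factor can be absorbed into the first unipotent factor of the next expression. Thus, after an automorphism of $U^k$ defined over $\bZ$, the left side of (\ref{equation:relation}) becomes $P(\tau, v)$ times an element of $U$, with $P$ as in Lemma~\ref{lemma:deodhar}.

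Let $\theta$ be one of the morphisms in that lemma, with source $\bT' \times \bA^b$ and $P \circ \theta = y \cdot \nu\vp \cdot y'$. By uniqueness in the Bruhat decomposition, (\ref{equation:relation}) pulls back to the equation $\vp = \nu^{-1}s_n^{-1}$. If it has a solution, then $\nu^{-1}s_n^{-1}$ is a $\Zb$-point of the subtorus $\vp(\bT')$. A surjection of split tori is surjective on $\Zb$-points, so the set of solutions is a finite union of translates of $(\ker \vp)^0 \times \bA^b$ by $\Zb$-points. Each translate is a cell $S$ mapping to $R_C$, and its $\Zb$-points give homomorphisms $\Pi \to \sK$.

We conclude that $R_C$ is a finite union of closed subvarieties $V$, each of which is the closure of the $G^0$-conjugates of the image of such an $S$. The big cell of $G^0$ is a cell, so each $V$ satisfies both hypotheses of Theorem~\ref{theorem:criterion}.
\end{proof}

\section{Filling fibers with tori}\label{section:fibers}

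Throughout this section, $G$ is a simply connected almost simple Chevalley group, with Lie algebra $\fg$ and Weyl group $W$. Write $\cl(s)$ for the conjugacy class of $s$. Recall that if $s \in T$ is regular, then its centralizer is $T$ and $\eta \mapsto \eta s \eta^{-1}$ is an isomorphism of varieties $U \to sU$. Fix $m \geq 4$ and regular elements $s_1, \dots, s_m \in T(\Qb)$, and define
\[
\psi: G^m \to G, \qquad \psi(\kappa) = \prod_{i=1}^m \kappa_i s_i \kappa_i^{-1}, \qquad Y_h = \psi^{-1}(h).
\]
Our aim is Lemma~\ref{lemma:fiber-density}, which says that one general integral point of $Y_h$ gives rise to a dense set of them, over the same number field. We begin with a standard application of character sums; compare \cite{Li} for the commutator map.

\begin{lemma}\label{lemma:irreducible}
The morphism $\psi$ is flat with irreducible (in particular nonempty) fibers. For $g \geq 2$, the same is true of the morphism $\mu: G^{2g} \to G$ given by $\mu = \prod_i [a_i, b_i]$.
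\end{lemma}

\begin{proof}
Fix $h$. Reduce modulo a large prime of a field of definition, and let $\bF_q$ run through the finite extensions of the residue field. By the formulas of Frobenius,
\[
\frac{|Y_h(\bF_q)|}{|G(\bF_q)|^{m-1}} = \sum_\vartheta \frac{\vartheta(s_1) \cdots \vartheta(s_m)\vartheta(h^{-1})}{\vartheta(1)^{m-1}}, \qquad \frac{|\mu^{-1}(h)(\bF_q)|}{|G(\bF_q)|^{2g-1}} = \sum_\vartheta \frac{\vartheta(h)}{\vartheta(1)^{2g-1}},
\]
where $\vartheta$ runs through the irreducible characters of $G(\bF_q)$. All elements of $s_iU(\bF_q)$ are conjugate to $s_i$, so $\vartheta(s_i)$ is the trace of $s_i$ on the $U(\bF_q)$-invariants of $\vartheta$. If these are nonzero, then $\vartheta$ embeds in a principal series representation, whose space of $U(\bF_q)$-invariants has dimension $|W|$. Hence $|\vartheta(s_i)| \leq |W|$. By \cite[Theorem 1.1]{LS}, we have $\sum_{\vartheta \neq 1} \vartheta(1)^{-2} \to 0$ as $q \to \infty$, so both sums tend to $1$.

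By the Lang--Weil estimates, the reduction of each fiber has the expected dimension, and exactly one geometric component of that dimension. No component can have smaller dimension, so the reduction is geometrically irreducible. This holds for almost all primes, and hence in characteristic $0$. Finally, an equidimensional morphism of smooth varieties is flat.
\end{proof}

We will use two kinds of isomorphisms between the schemes $Y_h$ attached to the same $h$ and different tuples $s$. Let $\omega \in G(\bZ)$ be the product of the $\sigma_\alpha$ along a reduced word for the longest element of $W$. The \textit{flip} at $i$ replaces $(\kappa_i, s_i)$ by $(\kappa_i\omega, \omega^{-1}s_i\omega)$. The \textit{rotation} at $i$ permutes $s$ cyclically and replaces $\kappa$ by
\[
(\kappa_{i+1}, \dots, \kappa_m, h^{-1}\kappa_1, \dots, h^{-1}\kappa_i).
\]

\begin{lemma}\label{lemma:dominant}
For all $h$ and all $1 < i \leq m$, the projection $Y_h \to G^2$, $\kappa \mapsto (\kappa_{i-1}, \kappa_i)$, is dominant.
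\end{lemma}

\begin{proof}
If $s, s'$ are regular, then $\cl(s)\cl(s')$ is dense in $G$. Indeed, the image of the differential of multiplication at $(x, x')$ is a translate of $(\fz(x) \cap \fz(x'))^\perp$, where $\fz$ denotes the centralizer in $\fg$, and two general Cartan subalgebras of $\fg$ intersect trivially. After a rotation we may assume $i = m$. Since $m - 2 \geq 2$, the product $\cl(s_1) \cdots \cl(s_{m-2})$ contains a dense open subset of $G$. This subset contains $h(xx')^{-1}$ for general $(x, x') \in \cl(s_{m-1}) \times \cl(s_m)$.
\end{proof}

Next we extract the open cell from the proof of Lemma~\ref{lemma:deodhar}. For $k \geq 3$, let $P_k: U^k \to G$ be given by $P_k(v) = v_1\omega v_2 \omega \cdots \omega v_k$.

\begin{lemma}\label{lemma:top-cell}
There is an open subscheme $D_k \subset U^{k-2}$, isomorphic over $\bQ$ to a split torus, and a surjective homomorphism $\vp: D_k \to T$, such that after an automorphism of $U \times D_k \times U$ the restriction of $P_k$ becomes
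\[
(u, z, u') \mapsto u\,\omega\vp(z)\,u'.
\]
Moreover, the first projection maps $D_k$ into $D_3$.
\end{lemma}

\begin{proof}
Begin with the constant normal form $\omega$, and multiply successively by $v_2\omega, \dots, v_{k-1}\omega$ as in the proof of Lemma~\ref{lemma:deodhar}. Since $\omega(\alpha) < 0$ for every simple root $\alpha$, we may choose the cell $z' \neq 0$ at each step, and then $\nu = \omega$ throughout. The changes of coordinates $z' = z + e$ are triangular, so the resulting torus $D_k$ is open in $U^{k-2}$, and it projects into $D_3$. The homomorphism $\vp$ is the product of the $\alpha^\vee(z')$. It is surjective because every simple root occurs. Finally, put $u = v_1y$ and $u' = y'v_k$.
\end{proof}

Suppose that $\kappa \in G^m$ satisfies $\kappa_i^{-1}\kappa_{i+1} = y_i\nu_iy_i'$ for all $i < m$, with $y_i, y_i' \in U$ and $\nu_i \in \omega T$. Put $y_0' = y_m = \nu_m = 1$. For $\eta \in U^m$ we have
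\[
\psi(\kappa\eta) = \kappa_1 \Big(\prod_{i=1}^m s_i \cdot (s_i^{-1}y_{i-1}'\eta_is_i\eta_i^{-1}y_i) \cdot \nu_i\Big) \kappa_m^{-1}.
\]
Moving all torus factors to the left, we obtain
\begin{equation}\label{equation:psi}
\psi(\kappa\eta) = \kappa_1\, d\, P_m(v_1(\eta_1), \dots, v_m(\eta_m))\, \kappa_m^{-1}.
\end{equation}
Here $v_i(\eta_i)$ is the conjugate of $s_i^{-1}y_{i-1}'\eta_is_i\eta_i^{-1}y_i$ by an element of $T$, and this element and $d \in T$ depend only on $s$ and the $\nu_j$. In particular, each $v_i$ is an automorphism of the variety $U$. We call $\kappa$ \textit{good} if it has the above form and $(v_2(1), \dots, v_{m-1}(1)) \in D_m$. This is an open condition. The formula for $v_i$ shows that $\kappa\eta$ is good if and only if $(v_2(\eta_2), \dots, v_{m-1}(\eta_{m-1})) \in D_m$.

\begin{lemma}\label{lemma:good}
Every $Y_h$ contains a good point. If $\kappa \in Y_h$ is good, then the scheme $Y_h \cap \kappa B^m$ has the following properties.
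\begin{enumerate}
    \item If $s$ and $\kappa$ are defined over $L$, then it contains an open neighborhood of $\kappa$ which is $L$-isomorphic to a split torus.
    \item Its tangent space at $\kappa$ surjects onto that of the last factor $\kappa_mB$.
\end{enumerate}
\end{lemma}

\begin{proof}
For general $\kappa \in G^m$, the elements $\kappa_i^{-1}\kappa_{i+1}$ and $\kappa_1^{-1}h\kappa_m$ lie in $U\omega TU$. By Lemma~\ref{lemma:top-cell}, the latter set is the image of $U \times D_m \times U$ under $P_m$. So by (\ref{equation:psi}), some $\kappa\eta$ is a good point of $Y_h$.

Now let $\kappa \in Y_h$ be good. The morphism $\psi$ is invariant under right multiplication by $T^m$. Thus (\ref{equation:psi}) and Lemma~\ref{lemma:top-cell} identify a neighborhood of $\kappa$ in $Y_h \cap \kappa B^m$ with the product of $T^m$ and a fiber of $\vp$. The component of this fiber through an $L$-point is a translate of the split torus $(\ker \vp)^0$, which gives (1). For (2), note that $v_2(1) \in D_3$ and that $P_3$ is smooth on $U \times D_3 \times U$. Hence the differential of $\psi$ at $\kappa$ is already surjective on the tangent space of $\kappa_1B \times \kappa_2B \times \kappa_3B$. Since $m \geq 4$, the claim follows.
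\end{proof}

Let $\Omega \subset G^m$ be the open set of those $\kappa$ which are good, and which for every $i$ remain good after the flip at $i$ followed by the rotation at $i$ (taking $h = \psi(\kappa)$). Lemma~\ref{lemma:good} applies to all tuples of regular elements, so by Lemma~\ref{lemma:irreducible} the set $\Omega$ meets every $Y_h$.

\begin{lemma}\label{lemma:fiber-density}
Let $L$ be a number field with $\sO_L^\times$ infinite, over which $s$ and $h$ are defined. Let $\sX$ be an affine $\sO_L$-scheme of finite type and let $f: Y_h \to \sX_L$ be an $L$-morphism. The set
\[
\Lambda = \{\kappa \in (\Omega \cap Y_h)(L) : f(\kappa) \in \sX(\sO_L)\}
\]
is either empty or dense in $Y_h$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda \neq \emptyset$, let $Z$ be its closure, and choose $\kappa \in \Lambda$ at which $Z$ is smooth. Identify the tangent space of $G^m$ at $\kappa$ with $\fg^m$ by left translation, and let $\fb$ and $\fb^-$ be the Lie algebras of $B$ and its opposite. Let $E \subset \fg^m$ be the tangent space of $Y_h$, and put
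\[
E_0 = E \cap \fb^m, \qquad E_i = E \cap (\fb^{i-1} \times \fb^- \times \fb^{m-i}) \quad (1 \leq i \leq m).
\]
Apply Lemma~\ref{lemma:good} to $\kappa$ and to its flipped and rotated versions. We find that each $E_i$ is the tangent space of a subvariety $S_i \subset Y_h$ through $\kappa$ which is $L$-isomorphic to a split torus, and that for $i \geq 1$ the projection $E_i \to \fb^-$ to the $i$th factor is surjective.

By Lemma~\ref{lemma:torus} and the openness of $\Omega$, the set $\Lambda \cap S_i$ is dense in $S_i$. Hence $S_i \subset Z$, and the tangent space of $Z$ contains every $E_i$. Given $\xi \in E$, we may subtract an element of $E_i$ to move $\xi_i$ into $\fb$, without changing the other coordinates modulo $\fb$. Doing this for all $i$ shows that $E = E_0 + \dots + E_m$. Since $Z$ is smooth at $\kappa$, we get $\dim Z \geq \dim Y_h$, and Lemma~\ref{lemma:irreducible} gives $Z = Y_h$.
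\end{proof}

\section{Proof of Theorem~\ref{theorem:exact}}\label{section:exact}

We first reduce to the setting of Section~\ref{section:fibers}. There is a central isogeny $\widetilde{G} \times A \to G$ of split groups, with $\widetilde{G}$ semisimple and simply connected and $A$ a torus. Choose a class $\widetilde{\sC}_j \times \{z_j\}$ mapping onto $\sC_j$. An isogeny of tori is finite, so Lemma~\ref{lemma:boundary} shows that $z_j$ and the invariants of $\widetilde{\sC}_j$ are integral. If we lift the generators of a point of $R_{\sC}$, with $c_j$ lifted to this class, then the relator becomes an element $(\zeta, \prod z_j)$ of the finite kernel. Thus $R_{\sC}$ is a finite union of images, under morphisms defined over $\Zb$, of varieties $\widetilde{R} \times A^{2g}$. Here $\widetilde{R}$ is the variety attached to $\widetilde{G}$ and the classes $\widetilde{\sC}_1, \dots, \widetilde{\sC}_n, \{\zeta^{-1}\}$. It is a product over the simple factors of $\widetilde{G}$, so we may assume that $G$ is simply connected and almost simple.

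Write $R = R_{\sC}$, $\sC = \prod_j \sC_j$, $r = \dim T$, and $m = 2g$. The projection $R \to \sC$ is a base change of $\mu$. By Lemma~\ref{lemma:irreducible}, $R$ is irreducible of dimension $(m - 1)\dim G + \dim \sC$. We construct one integral point of $R$, and then enlarge it to a dense set in three stages. \smallskip

By Lemma~\ref{lemma:boundary}, there are $c_j^0 \in \sC_j \cap B$ whose images in $T = B/U$ are integral. For $0 \leq j \leq n$, let $p_j = c_1^0 \cdots c_j^0$ and let $d_j \in T(\Zb)$ be its image. Since $\Zb^\times$ has infinite rank, there is $t \in T(\Zb)$ such that each $t^{-1}d_j$ generates a dense subgroup of $T$. In particular $t$ is regular, so there is $b \in U(\Qb)$ with $[t, b]p_n = d_n$. This equation is preserved if we conjugate $b$ and all the $c_j^0$ by an element of $T$. Using the value of the sum of the positive coroots at a sufficiently divisible integer, we arrange that $b, c_j^0 \in B(\Zb)$. (At each place, this translates the fixed locus of these elements along the standard apartment until it contains the origin.)

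Let $w \in N_G(T)(\bZ)$ lift a Coxeter element. It is regular of finite order \cite{Kostant}, so it is conjugate to a regular $t_1 \in T(\Zb)$. The map $\tau \mapsto [w, \tau]$ is an isogeny of $T$, so $[w, \tau] = d_n^{-1}$ for some $\tau \in T(\Zb)$. Put $t_2 = \dots = t_g = t$. Then
\[
(a_1, b_1) = (w, \tau), \qquad (a_i, b_i) = (t, 1) \quad (1 < i < g), \qquad (a_g, b_g) = (t, b), \qquad c_j = c_j^0
\]
defines a $\Zb$-point of $V = \{\rho \in R : \rho(a_i) \in \cl(t_i) \text{ for all } i\}$. \smallskip

\textit{Stage 1: one fiber.} Apply Section~\ref{section:fibers} with $s_{2i-1} = t_i$ and $s_{2i} = t_i^{-1}$, and let
\[
\sY = \{(\kappa, c) \in G^m \times \sC : \psi(\kappa)c_1 \cdots c_n = 1\}.
\]
The projection $\sY \to \sC$ is flat, and its fibers $\sY_c$ are among the $Y_h$, so $\sY$ is irreducible. We also write $\Omega$ for the preimage of $\Omega$ in $\sY$. The formulas
\[
a_i = \kappa_{2i-1}t_i\kappa_{2i-1}^{-1}, \qquad b_i = \kappa_{2i}\kappa_{2i-1}^{-1}
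\]
define a surjection $\pi: \sY \to V$ whose fibers are $T^g$-orbits. Thus $V$ is irreducible of dimension $\dim R - gr$.

The closed irreducible subvariety $\pi(\sY_{c^0})$ of $\uHom(\Pi, G)_{\Qb}$ has a $\Zb$-point. By Lemma~\ref{lemma:rumely}, so does its dense constructible subset $\pi(\Omega \cap \sY_{c^0})$. Choose a preimage of such a point in $\Omega \cap \sY_{c^0}$, and choose a number field $L$ with $\sO_L^\times$ infinite over which this preimage and the $t_i$ are defined. \textit{The field $L$ is now fixed.} Let
\[
\Lambda = \{Q \in \sY(L) : \pi(Q) \in \Hom(\Pi, G(\sO_L))\}.
\]
By Lemma~\ref{lemma:fiber-density}, the closure $\overline{\Lambda}$ contains every fiber $\sY_c$ which meets $\Lambda \cap \Omega$. In particular it contains $\sY_{c^0}$. \smallskip

\textit{Stage 2: moving the punctures.} We claim that $\overline{\Lambda} = \sY$. Let $Z$ be an irreducible component of $\overline{\Lambda}$ containing $\sY_{c^0}$. The points of $\Lambda \cap \Omega \cap Z$ lying on no other component are dense in $Z$, and the fiber through each of them lies in $Z$. Since $\sY \to \sC$ is open, $Z$ is the preimage of a closed set $\sC' \subset \sC$ containing $c^0$.

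Fix $1 \leq j \leq n$. For $\gamma \in G$ and $c \in \sC$, let $\gamma \cdot c$ be the result of conjugating $c_1, \dots, c_j$ by $\gamma$ and leaving the other entries unchanged. Define an automorphism $\beta$ of $\sY$ by
\[
\beta(\kappa, c) = ((\kappa_1, \dots, \kappa_{m-1}, y\kappa_m), \, y \cdot c), \qquad y = \kappa_ms_m\kappa_m^{-1}c_1 \cdots c_j.
\]
The function $y$ is $\beta$-invariant. In terms of $\pi$, we have $y = b_ga_g^{-1}b_g^{-1}c_1 \cdots c_j$, and $\beta$ replaces $b_g$ by $yb_g$. So $\beta(\Lambda) = \Lambda$, and hence $\beta^e(Z) = Z$ for some $e \geq 1$. By Lemma~\ref{lemma:dominant}, it follows that
\[
y^e \cdot c \in \sC' \qquad \text{for all } c \in \sC' \text{ and } y \in \cl(s_m)c_1 \cdots c_j.
\]
Fix $c \in \sC'$ and put $p = c_1 \cdots c_j$. Applying the last display to the points $\gamma \cdot c$, we see that the closed set $\{\gamma \in G : \gamma \cdot c \in \sC'\}$ is stable under right multiplication by $y^e$ for every $y \in \cl(s_m)p$. It therefore contains the closed subgroup $H$ generated by these elements $y^e$.

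We show that $H = G$ whenever $p$ is conjugate to $p_j$. For this we may assume $p = p_j$. Then $\cl(s_m)p$ contains $t^{-1}d_jU$, which consists of the $U$-conjugates of $t^{-1}d_j$. By the choice of $t$, the group $H$ contains all $U$-conjugates of $T$, so $H \supset B$. For the same reason, $y^e$ is regular semisimple for all $y$ in a dense open subset of $\cl(s_m)p$. For such $y$, the unique maximal torus containing $y^e$ lies in the parabolic subgroup $H$, and it contains $y$. Thus $\cl(s_m)p \subset H$. As $p \in H$ and $\cl(s_m)$ generates $G$, we obtain $H = G$.

Now start from $c^0$ and apply this for $j = n, n - 1, \dots, 1$ in turn. At step $j$, the entries $c_1, \dots, c_j$ have so far been conjugated only simultaneously, so their product is conjugate to $p_j$. We conclude that $\sC'$ contains $(\gamma_jc_j^0\gamma_j^{-1})_j$ for all $\gamma_1, \dots, \gamma_n \in G$. So $\sC' = \sC$, proving the claim. \smallskip

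\textit{Stage 3: moving the eigenvalues.} Let $I$ be the closure in $R$ of $R \cap \Hom(\Pi, G(\sO_L))$. By Stage 2, we have $V \subset I$. Also, $I$ is stable under the Dehn twists $a_i \mapsto a_ib_i$ and their inverses. Let $V'$ be the variety of tuples $(\rho, z_1, \dots, z_g)$ such that $\rho \in V$, each $b_i = \rho(b_i)$ is regular semisimple, and $z_i$ lies in the torus $Z_G(b_i)$. Define $\delta: V' \to R$ by replacing each $a_i$ with $a_iz_i$.

By Lemma~\ref{lemma:dominant}, each map $(a_i, b_i): V \to \cl(t_i) \times G$ is dominant. Hence $V'$ is nonempty and irreducible of dimension $\dim V + gr = \dim R$. Moreover, for very general $\rho \in V(\bC)$ each $b_i$ generates a dense subgroup of $Z_G(b_i)$, so $\delta(V') \subset I$.

The condition that $a_iZ_G(b_i)$ meet $\cl(t_i)$ transversely at $a_i$ is open, and it holds when $a_i = t_i$ and $b_i \in T$ is regular. By dominance, it holds for all $i$ at a general $\rho \in V$. For such $\rho$, the point $(\rho, 1, \dots, 1)$ is isolated in its fiber under $\delta$. Therefore $\dim I \geq \dim V' = \dim R$. Since $R$ is irreducible, $I = R$, and Theorem~\ref{theorem:exact} is proved.

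\section{Proof of Theorem~\ref{theorem:main}}\label{section:main}

The quotient map $R_C \to X_C$ is surjective on $\Qb$-points and sends $\sO_L$-points to $\sO_L$-points, so it is enough to treat $R_C$. If $n \geq 1$, this is Lemma~\ref{lemma:punctured}. If $n = 0$ and $g \geq 2$, then $G = G^0$ and Theorem~\ref{theorem:exact} applies. If $n = g = 0$, then $\Pi$ is trivial. We are left with $\Pi = \bZ^2$. \smallskip

Let $x_0, y_0 \in G(\Qb)$ be commuting elements of finite order, and let $S$ be a torus in $G_{\Qb}$ centralizing both. Let $V(x_0, y_0, S)$ be the closure of the $G^0$-conjugates of $x_0S \times y_0S$. It is dominated by a cell, and it contains the homomorphism $(x_0, y_0)$ with finite image. By Theorem~\ref{theorem:criterion}, integral points are potentially dense in it. There are only countably many such subvarieties. If they cover $\Hom(\bZ^2, G(\bC))$, then every irreducible component is one of them, and the theorem follows.

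So let $x, y \in G(\bC)$ commute, with Jordan decompositions $x = x_s\exp X$ and $y = y_s\exp Y$. The identity component $H$ of the centralizer of $x_s$ and $y_s$ is reductive, and $X, Y$ are commuting elements of its Lie algebra. Let $S$ be a maximal torus of $H$. By \cite[Theorem A]{Richardson}, the pair $(X, Y)$ is a limit of $H$-conjugates of pairs in the Lie algebra of $S$. Exponentiating, we see that $(x, y)$ is a limit of $H$-conjugates of points of $x_sS \times y_sS$.

The closed subgroup generated by $x_s$, $y_s$, and $S$ is diagonalizable, and its identity component is $S$ by maximality. Hence $x_sS = x_0S$ and $y_sS = y_0S$ for elements $x_0, y_0$ of finite order in this subgroup, and $S$ is a maximal torus of their common centralizer. Homomorphisms from a finite group to $G_{\bC}$ have open $G^0$-orbits, and maximal tori are conjugate. So after conjugating by $G^0(\bC)$, we may assume that $x_0$, $y_0$, and $S$ are defined over $\Qb$. Then $(x, y)$ lies in $V(x_0, y_0, S)$, which completes the proof.

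\begin{remark}
For connected $G$, a regular conjugacy class is open in its fiber of $\chi$. Thus Theorem~\ref{theorem:main} implies the conclusion of Theorem~\ref{theorem:exact} in every genus when all $\sC_j$ are regular. We do not know whether it holds for arbitrary $G$ and arbitrary classes when $g \leq 1$. We also prove nothing here about the conjecture of \cite{CL} for varieties of dimension greater than one.
\end{remark}

\begin{thebibliography}{OAI26}

\bibitem[BS64]{BS}
A.~Borel and J.-P. Serre.
\newblock Th\'eor\`emes de finitude en cohomologie galoisienne.
\newblock {\em Comment. Math. Helv.}, 39:111--164, 1964.

\bibitem[CL25]{CL}
S.~Coccia and D.~Litt.
\newblock Density of integral points in the Betti moduli of quasi-projective varieties.
\newblock Preprint, 2025.

\bibitem[Cot23]{Cotner}
S.~Cotner.
\newblock Morphisms of character varieties.
\newblock Preprint, 2023.

\bibitem[Deo85]{Deodhar}
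V.~V. Deodhar.
\newblock On some geometric aspects of Bruhat orderings. I. A finer decomposition of Bruhat cells.
\newblock {\em Invent. Math.}, 79:499--511, 1985.

\bibitem[dJE24]{dJE}
J.~de~Jong and H.~Esnault.
\newblock Integrality of the Betti moduli space.
\newblock {\em Trans. Amer. Math. Soc.}, 377, 2024.

\bibitem[FG06]{FG}
V.~Fock and A.~Goncharov.
\newblock Moduli spaces of local systems and higher Teichm\"uller theory.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 103:1--211, 2006.

\bibitem[Gol97]{Goldman}
W.~M. Goldman.
\newblock Ergodic theory on moduli spaces.
\newblock {\em Ann. of Math. (2)}, 146:475--507, 1997.

\bibitem[Kos59]{Kostant}
B.~Kostant.
\newblock The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group.
\newblock {\em Amer. J. Math.}, 81:973--1032, 1959.

\bibitem[Lar95]{Larsen}
M.~Larsen.
\newblock Maximality of Galois actions for compatible systems.
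\newblock {\em Duke Math. J.}, 80:601--630, 1995.

\bibitem[Li93]{Li}
J.~Li.
\newblock The space of surface group representations.
\newblock {\em Manuscripta Math.}, 78:223--243, 1993.

\bibitem[LS05]{LS}
M.~W. Liebeck and A.~Shalev.
\newblock Character degrees and random walks in finite groups of Lie type.
\newblock {\em Proc. London Math. Soc. (3)}, 90:61--86, 2005.

\bibitem[MB89]{MB}
L.~Moret-Bailly.
\newblock Groupes de Picard et probl\`emes de Skolem. I.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 22:161--179, 1989.

\bibitem[Mel19]{Mellit}
A.~Mellit.
\newblock Cell decompositions of character varieties.
\newblock Preprint, 2019, arXiv:1905.10685.

\bibitem[OAI26]{OpenAI}
OpenAI.
\newblock Integral points on character varieties of curves.
\newblock Preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Ric79]{Richardson}
R.~W. Richardson.
\newblock Commuting varieties of semisimple Lie algebras and algebraic groups.
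\newblock {\em Compositio Math.}, 38:311--327, 1979.

\bibitem[Rum86]{Rumely}
R.~S. Rumely.
\newblock Arithmetic over the ring of all algebraic integers.
\newblock {\em J. Reine Angew. Math.}, 368:127--133, 1986.

\bibitem[Ser96]{Serre}
J.-P. Serre.
\newblock Exemples de plongements des groupes $\mathrm{PSL}_2(\bF_p)$ dans des groupes de Lie simples.
\newblock {\em Invent. Math.}, 124:525--562, 1996.

\bibitem[Ste68]{Steinberg}
R.~Steinberg.
\newblock {\em Endomorphisms of linear algebraic groups}.
\newblock Mem. Amer. Math. Soc., No. 80, 1968.

\bibitem[Wha20]{Whang}
J.~P. Whang.
\newblock Nonlinear descent on moduli of local systems.
\newblock {\em Israel J. Math.}, 240:935--1004, 2020.

\end{thebibliography}

\end{document}
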